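\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sT}{\mathcal T}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
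\DeclareMathOperator{\Spec}{Spec}

\title[A $p$-adic analogue of Bowen's theorem]{Higgs bundles on nodal curves modulo $p^2$ and a $p$-adic analogue of Bowen's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd. If a family of abelian varieties of any dimension over a nodal curve lifts modulo $p^2$, then each rational component on which it varies has at least $p+1$ branches at nodes. We give two sharp applications over unramified $p$-adic fields. The limit set of a Mumford curve carrying a non-isotrivial abelian scheme with good reduction has Hausdorff dimension at least $1$, with equality only for Shimura curves. Compact sets of length zero are removable for maps to the good reduction locus of $\sA_g$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>2$, and put $W=W(k)$, $W_2=W/p^2$ and $K=W[1/p]$. For a family of abelian varieties over a smooth projective curve over $W_2$, the crystalline Frobenius does part of the work of the Hodge metric: it forces the Kodaira--Spencer Higgs bundle in characteristic $p$ to be semistable. Results of this kind are due to Ogus--Vologodsky \cite{OV} and Sheng--Xin--Zuo \cite{SXZ}, and were developed further in \cite{LSZ} and \cite{La}. The authors of \cite{SXZ} also considered nodal curves. They showed that a normal crossing divisor $D+C$ on a Hilbert modular surface, with $D$ a supersingular line, does not lift to $W_2$ if $D\cdot C\le p-1$.

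Over $\C$, one of the main consequences of semistability is the Arakelov inequality, whose equality case characterizes Shimura curves (Viehweg--Zuo \cite{ViZ}). In this paper we show that on nodal curves the Frobenius gives an inequality of a different kind. It bounds the branching of the dual graph from below in terms of $p$ alone, and its equality case again characterizes Shimura curves. The basic result is the following.

\begin{theorem}\label{thm:nodal}
Let $\sZ$ be a flat $W_2$-scheme whose closed fibre is a nodal curve, and $A$ an abelian scheme over $\sZ$. Let $D$ be the normalization of a proper component of the closed fibre, and $n$ the number of points of $D$ lying over nodes.
\begin{itemize}
\item[i)] Every Higgs subbundle of the Kodaira--Spencer Higgs bundle of $A_D$ has slope at most $pn/(p-1)$.
\item[ii)] If $A_D$ is isogenous to a constant family but is not isotrivial, then $n\ge p$.
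\item[iii)] If $D\cong\PP^1$ and $A_D$ is not isotrivial, then $n\ge p+1$.
\end{itemize}
\end{theorem}

The bounds in i) and iii) are attained. For $n=0$, part i) is the semistability recalled above and part ii) is a theorem of Cheng \cite{Ch}.

Our main application concerns Mumford curves $X=\Gamma\backslash(\PP^1-\sL)$ of genus at least $2$, where $\Gamma\subset\mathrm{PGL}_2(K)$ is a Schottky group with limit set $\sL$. We say that an abelian scheme over $X$ has \emph{good reduction} if it extends to an abelian scheme over some proper flat $W$-model of $X$.

\begin{theorem}\label{thm:bowen}
Let $X$ be a Mumford curve over $K$ which carries a non-isotrivial abelian scheme $A$ with good reduction.
\begin{itemize}
\item[i)] The limit set $\sL$ has Hausdorff dimension at least $1$, and $X$ has genus at least $(p+1)/2$.
\item[ii)] The dimension equals $1$ if and only if $\sL=\PP^1(\Q_p)$ after a change of coordinate. In this case $A$ reaches the Arakelov bound and $X$ is a Shimura curve.
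\end{itemize}
\end{theorem}

Nothing is assumed about the dimension, the endomorphisms or the Newton polygon of $A$. The term Shimura curve is used as in \cite{Mo}: over $\C$, the curve is an arithmetic quotient of the upper half plane and its period map is totally geodesic. The theorem is a converse to the \v Cerednik--Drinfeld uniformization \cite{Dr}, \cite{BC}, which provides curves with $\sL=\PP^1(\Q_p)$. It has the shape of Bowen's theorem \cite{Bo} that the limit set of a quasi-Fuchsian surface group has dimension at least $1$, with equality only for a circle. The difference is that $\sL$ is a Cantor set, so the lower bound has no topological source. Good reduction cannot be omitted, since the Kodaira--Parshin construction puts a non-isotrivial abelian scheme on every curve of genus at least $2$.

The second application is an analogue of Painlev\'e's theorem on sets of length zero. Let $\sA_g$ be the moduli scheme over $W$ of principally polarized abelian varieties with a full level structure, of a level which is at least $3$ and prime to $p$. Its good reduction locus $\sA_g^{\rm good}$ is the rigid generic fibre of its $p$-adic completion. Let $\Delta$ be the closed unit disc over $K$.

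\begin{theorem}\label{thm:painleve}
Let $\sL\subset\Delta(K)=W$ be a compact set which contains no isometric copy of $p^j\Z_p$ for any $j$; for instance, a compact set of one-dimensional Hausdorff measure zero. Then for every $g$, every rigid analytic map $\Delta-\sL\to\sA_g^{\rm good}$ over $K$ extends to $\Delta$. For $\sL=\Z_p$ and $g=2$ there is a map which does not extend.
\end{theorem}

When $\sL$ is a point, this is a case of the $p$-adic Borel extension theorem of Oswal--Shankar--Zhu \cite{OSZ}; see also \cite{OP} and \cite{BOSY}. Those results allow ramified base fields. Our method uses in an essential way that $p$ is a uniformizer, and we do not know whether Theorems \ref{thm:bowen} and \ref{thm:painleve} remain true over ramified fields.

We normalize $|p|=1/p$. An abelian scheme over a curve is called isotrivial if it becomes constant on a finite \'etale cover. The slope of a bundle is denoted by $\mu$, and the absolute Frobenius of $D$ by $F_D$.

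\section{Dieudonn\'e crystals on curves}

\subsection{Smooth case}\label{ss:smooth}
Let $D$ be a smooth projective curve over $k$, $\hat D$ a smooth formal lifting over $W$, and $A_D$ an abelian scheme of dimension $g$ over $D$. Let $(\sH,\nabla)$ be the value on $\hat D$ of the Dieudonn\'e crystal of $A_D$ (see \cite{BBM}). Then $H=\sH/p\sH$ is the first de Rham cohomology. Write $\omega\subset H$ for the Hodge bundle and $Q=H/\omega$. The Kodaira--Spencer Higgs bundle is $E=\omega\oplus Q$, with Higgs field $\theta:\omega\to Q\otimes\Omega^1_D$.

Let $\sF\subset\sH$ be the inverse image of $\omega$. Following Faltings \cite{Fa}, put $\tilde E=\sF/p\sF$. Multiplication by $p$ identifies $Q$ with $p\sH/p\sF$, so there is an exact sequence
\begin{equation}\label{eq:tilde}
0\to Q\to\tilde E\xrightarrow{\ \pi\ }\omega\to0 .
\end{equation}
The operator $p\nabla$ induces the Higgs field $\tilde\theta=\theta\circ\pi$ on $\tilde E$.

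For a local Frobenius lifting $\phi$ on $\hat D$, the crystal provides horizontal maps $F_\phi:\phi^*\sH\to\sH$ and $V_\phi:\sH\to\phi^*\sH$. Both composites equal $p$, and the image of $V_\phi$ is $\phi^*\sF$. Hence $F_\phi/p$ induces an isomorphism
$$\Phi_\phi:F_D^*\tilde E\xrightarrow{\ \sim\ }H$$
over the domain of $\phi$. It carries the pull-back of \eqref{eq:tilde} to the globally defined conjugate filtration
\begin{equation}\label{eq:conj}
0\to F_D^*Q\to H\xrightarrow{\ V\ }F_D^*\omega\to0 .
\end{equation}
In particular $\deg H=p\deg H$, so $\deg H=0$.

We use two standard facts.
\begin{itemize}
\item[(A)] One has $\deg\omega\ge0$, with equality if and only if $A_D$ is isotrivial \cite[Ch.~V, \S2]{FC}. The same holds in characteristic zero. An isotrivial family has $\theta=0$.
\item[(B)] An abelian scheme over $\PP^1_k$ is isogenous to a constant one \cite[Theorem 2.1]{Oo}. In particular its $p$-rank is constant.
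\end{itemize}

\subsection{Nodal case}\label{ss:nodal}
Let $\sZ$, $A$ and $D$ be as in Theorem \ref{thm:nodal}; we only require $\sZ$ to be locally of finite type. Let $D^\circ\subset D$ be the complement of the points over nodes, and $\sZ^\circ$ the corresponding open subscheme of $\sZ$. For each $P\in D-D^\circ$, write the completed local ring of $\sZ$ at the node as
$$R=W_2[[x,y]]/(xy-pc),\qquad c\in k,$$
where $P$ corresponds to the branch $y=0$. Then $R[1/x]=W_2((x))$, with $y=pc/x$. Let $\theta_P':\omega_P\to Q_P$ be the Higgs field of the \emph{other} branch $x=0$, evaluated on $\partial_y$ at the origin.

\begin{definition}
The point $P$ is \emph{active} if $c\,\theta'_P\ne0$. We denote the set of active points by $\Sigma$.
\end{definition}

If $P$ is active, then by (A) the family is not isotrivial on the other branch. The dual abelian scheme has the same active points as $A$.

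We extend $\sZ^\circ$ to a lifting of $D$ over $W_2$ as follows: a function at the generic point of $\sZ^\circ$ is regular at $P$ if its image in $W_2((x))$ lies in $W_2[[x]]$. These functions surject onto $\sO_{D,P}$, because every element of $k((x))/k[[x]]$ is the principal part of a rational function. The kernel is $p\,\sO_{D,P}$, so we obtain a flat lifting. We choose $\hat D$ to be a further lifting to $W$.

Over $D^\circ$ we now have $\sH/p^2\sH=H^1_{dR}(A/\sZ^\circ)$. The Hodge bundle of $A$ lies in $\sF/p^2\sH$, and its image in $\tilde E$ defines a splitting
$$s:\omega|_{D^\circ}\to\tilde E|_{D^\circ}$$
of \eqref{eq:tilde}.

\begin{lemma}\label{lem:pole}
At $P\in D-D^\circ$ the splitting $s$ has at most a simple pole, with residue $c\,\theta'_P$. Thus the poles of $s$ are exactly the active points.
\end{lemma}

\begin{proof}
Deformations of $p$-divisible groups are unobstructed, so the $p$-divisible group of $A_R$ lifts to $W_2[[x,y]]$. Let $(M,\nabla,Fil^1)$ be the value of its crystal on this ring, with the Hodge filtration. Consider the maps $a,b:W_2[[x,y]]\to W_2((x))$ with $a(y)=0$ and $b(y)=pc/x$. They agree modulo $p$, and by the Taylor formula the canonical isomorphism $b^*M\cong a^*M$ is
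$$b^*e\longmapsto a^*e+\frac{pc}{x}\,a^*(\nabla_{\partial_y}e).$$
The completed stalk of $\sH/p^2\sH$ at $P$ is $M/yM\subset a^*M$, and the Hodge bundle of $A$ is $b^*Fil^1$. So for $e\in Fil^1$, with image $\bar e$ in $\omega$, we have
$$s(\bar e)=[a^*e]+\frac cx\,\bigl(\nabla_{\partial_y}e \bmod (p,y,Fil^1)\bigr).$$
The first term is regular at $P$. The second lies in $x^{-1}Q$ and has residue $c\,\theta_P'(\bar e)$.
\end{proof}

\section{The construction}

We keep the notation of \S\ref{ss:nodal}. Throughout this section $n$ denotes the number of \emph{active} points. We prove Theorem \ref{thm:nodal} for this smaller number.

\subsection{Local construction and gluing}
The next statement is the construction of \cite[\S2]{SXZ}, applied to $\tilde E$ in place of $E$.

\begin{proposition}\label{prop:constr}
Let $\tilde G\subset\tilde E$ be a $\tilde\theta$-stable subsheaf. The local subsheaves $\Phi_\phi(F_D^*\tilde G)$ glue to a horizontal subsheaf $H(\tilde G)\subset H$ of slope $p\,\mu(\tilde G)$. If $\tilde\theta$ vanishes on $\tilde G$, then $H(\tilde G)\cong F_D^*\tilde G$.
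\end{proposition}

\begin{proof}
Let $z$ be a local coordinate, $\phi$ and $\psi$ two Frobenius liftings, and $e$ a section of $\sF$. The Taylor formula and the horizontality of $F_\phi$ read
\begin{align*}
F_\phi(1\otimes e)&=\sum_{j\ge0}\frac{(\phi(z)-\psi(z))^j}{j!}\,F_\psi(1\otimes\nabla_{\partial_z}^je),\\
\nabla_{\partial_z}F_\phi(1\otimes e)&=\partial_z\phi(z)\cdot F_\phi(1\otimes\nabla_{\partial_z}e).
\end{align*}
Divide by $p$ and reduce modulo $p$. The terms with $j\ge2$ disappear, as $p$ is odd. For the class $\bar e\in\tilde E$ we get
\begin{align*}
\Phi_\phi(1\otimes\bar e)&=\Phi_\psi(1\otimes\bar e)+\frac{\phi(z)-\psi(z)}p\,\Phi_\psi(1\otimes\tilde\theta_{\partial_z}\bar e),\\
\nabla_{\partial_z}\Phi_\phi(1\otimes\bar e)&=\frac{\partial_z\phi(z)}p\,\Phi_\phi(1\otimes\tilde\theta_{\partial_z}\bar e).
\end{align*}
Hence the local subsheaves glue and are horizontal. The first formula also shows that $H(\tilde G)$ is an extension of $F_D^*\pi(\tilde G)$ by $F_D^*(\tilde G\cap Q)$, which gives its slope. If $\tilde\theta$ vanishes on $\tilde G$, the restriction of $\Phi_\phi$ to $F_D^*\tilde G$ does not depend on $\phi$.
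\end{proof}

\subsection{The slope inequality}
Let $\nu$ be the maximal slope of a Higgs subsheaf of $E$, and $\mu_\nabla$ the maximal slope of a horizontal subsheaf of $H$. The following proves Theorem \ref{thm:nodal} i).

\begin{proposition}\label{prop:slope}
One has $\mu_\nabla\le\nu\le pn/(p-1)$.
\end{proposition}

\begin{proof}
The grading of a horizontal subsheaf by the Hodge filtration is a Higgs subsheaf of the same slope. So $\mu_\nabla\le\nu$.

Let $G\subset E$ be a Higgs subsheaf of slope $\nu$. Put $G^0=G\cap Q$ and let $G^1$ be the image of $G$ in $\omega$, so that $\theta(G^1)\subset G^0\otimes\Omega_D^1$. By Lemma \ref{lem:pole},
$$\tilde G=G^0+s\bigl(G^1(-\Sigma)\bigr)$$
is a subsheaf of $\tilde E$. It is $\tilde\theta$-stable and has slope at least $\nu-n$. Proposition \ref{prop:constr} gives $p(\nu-n)\le\mu_\nabla\le\nu$.
\end{proof}

\begin{remark}
Take a fine Shimura curve over $\Q$, attached to a quaternion division algebra split at $p$, with Iwahori level at $p$. Its closed fibre consists of two curves of some genus $h$ meeting in $(p-1)(h-1)$ points. On one of them the family is a Frobenius pull-back, with $\theta=0$ and $\mu(\omega)=p(h-1)$. So the upper bound is attained.
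\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:nodal} ii) for $D$ of positive genus]
By assumption the horizontal sections of $\sH$ form a $W$-lattice of rank $2g$. Its reduction injects into the horizontal sections of $H$. By Cartier descent, the subsheaf of $H$ which it generates is $F_D^*J$, where $J$ is a vector bundle generated by $2g$ linearly independent global sections. If $J$ had rank $2g$, then $H$ would be trivial because $\deg H=0$. This is impossible as $\deg\omega>0$. So $h^0(J)>\rank J$.

A non-zero map from a globally generated bundle to $\sO$ splits. Therefore $J=\sO^a\oplus J'$, where $J'$ is globally generated of rank $r\ge1$ and $H^0(J'^\vee)=0$. Choose $r+1$ sections generating $J'$. Dualizing
$$0\to(\det J')^{-1}\to\sO^{r+1}\to J'\to0$$
gives $h^0(\det J')\ge r+1$. As $D$ is not rational, $\deg J'\ge r+1$. Hence $\mu_\nabla\ge p\,\mu(J')>p$, and $n>p-1$ by Proposition \ref{prop:slope}.
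\end{proof}

\subsection{Rational components}\label{ss:rational}
From now on $D=\PP^1$ and $A_D$ is not isotrivial. We prove that $n\ge p+1$, which completes the proof of Theorem \ref{thm:nodal}.

Suppose that a bundle $\bigoplus\sO(d_i)$ on $\PP^1$ has a connection. The sum of the summands of degree at least $d$ is horizontal, because its second fundamental form vanishes for degree reasons. So each isotypic piece $\sO(d)^r$ inherits a connection, and its Atiyah class shows that $p$ divides $d$. This connection is unique, since $H^0(\Omega^1_{\PP^1})=0$.

Let $H^+\cong\sO(d)^r$ be the piece of highest degree in $H$. Since $\deg\omega>0$, the integer $d$ is a positive multiple of $p$. By \eqref{eq:conj} the summands of $Q$ have degree at most $d/p<d$. Hence $H^+\subset\omega$. As $H^+$ is horizontal, $\theta$ vanishes on it.

\begin{lemma}\label{lem:large}
If $H$ has a summand whose degree is at least $2p$ in absolute value, then $n\ge p+2$.
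\end{lemma}

\begin{proof}
Passing to the dual abelian scheme if necessary, we may assume $d\ge2p$. The subsheaf $\tilde G=s(H^+(-\Sigma))$ is killed by $\tilde\theta$. So $H(\tilde G)\cong\sO(p(d-n))^r$, and $p(d-n)\le d$.

Suppose that equality holds. Then $\Sigma$ is not empty and $H(\tilde G)=H^+$, so that $V(H^+)=F_D^*(H^+(-\Sigma))$. The $p$-rank of a fibre is the stable rank of $V:\omega\to F_D^*\omega$ at that point. The contribution of $H^+$ is $r$ generically and $0$ along $\Sigma$. The contribution of $\omega/H^+$ cannot increase under specialization. This contradicts (B).

Thus $n>(p-1)d/p\ge2p-2\ge p+1$.
\end{proof}

It remains to treat the case where all summands of $H$ have degree $p$, $0$ or $-p$. Since $\deg H=0$, there is then a horizontal filtration $H^+\subset H^0\subset H$ with
$$H^+\cong\sO(p)^r,\qquad H^0/H^+\cong\sO^m,\qquad H^-:=H/H^0\cong\sO(-p)^r .$$
By \eqref{eq:conj} the summands of $\omega$ have degree at least $-1$, so $\omega\subset H^0$. Let $\sH^+$ and $\sH^0$ be the inverse images of $H^+$ and $H^0$ in $\sH$. They are stable under $\nabla$, and
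$$p\sH^+\subset p\sF\subset p\sH^0\subset p\sH\subset\sH^+\subset\sF\subset\sH^0\subset\sH .$$
Put $B=\sH^+/p\sH^0$. This is a subquotient of $\tilde E$, but unlike $\tilde E$ it carries a connection. There is a horizontal exact sequence
$$0\to H^-\to B\to H^+\to0,$$
and $s$ induces a rational splitting $s_B$ of it, with at most simple poles along $\Sigma$.

\begin{lemma}\label{lem:B}
The bundle $B$ is trivial.
\end{lemma}

\begin{proof}
It has degree $0$, and the degrees of its summands are divisible by $p$. So it suffices to exclude a non-zero map $\sO(p)\to B$. Such a map stays non-zero in $H^+$, so its image $L$ is a subbundle. The summands of $B/L$ have degree at most $p$, so $L$ is horizontal.

The inverse image of $L$ in $\sH^+/p\sH^+$ is an extension of $L$ by $\sO^m$. It has a connection and degree $p$, hence a summand of degree at least $p$. This gives a map $\sO(p)\to\sH^+/p\sH^+$ which is non-zero in $L$. Its image in $\sH^+/p\sF\subset\tilde E$ is a copy of $\sO(p)$ killed by $\tilde\theta$. By Proposition \ref{prop:constr}, $H$ contains $\sO(p^2)$, which is absurd.
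\end{proof}

\begin{lemma}\label{lem:poles}
Let $L\cong\sO(p)$ be a subbundle of $H^+$. Then $s_B|_L$ has at least $p+1$ poles.
\end{lemma}

\begin{proof}
Let $\Sigma_L\subset\Sigma$ be the set of its poles. It is not empty by Lemma \ref{lem:B}. The subbundle $L$ is horizontal in $H^+$, so $\nabla\circ s_B-(s_B\otimes1)\circ\nabla$ defines an $\sO$-linear map
$$L\longrightarrow H^-\otimes\Omega^1_D(2\Sigma_L).$$
This map is non-zero, since the derivative of a simple pole is a double pole. Comparing degrees gives $p\le-p-2+2\#\Sigma_L$.
\end{proof}

Lemmas \ref{lem:large} and \ref{lem:poles} show that $n\ge p+1$ in all cases. \qed

\subsection{The extremal case}
Assume that $n=p+1$. By Lemma \ref{lem:large} the filtration $H^+\subset H^0\subset H$ is available. Over $D^\circ$, the image of the Hodge bundle of $A/\sZ^\circ$ in $\sH^0/p\sH^0$ is a subbundle of rank $g$. Let $\omega^\natural$ be its extension to a subbundle over $D$.

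\begin{proposition}\label{prop:extremal}
Let $r=\rank H^+\ge1$. There is an integer $r'\le r$ such that the following statements hold.
\begin{itemize}
\item[i)] For each $P\in\Sigma$, the map $\theta'_P$ has rank at least $r$.
\item[ii)] One has $\deg\omega=pr-r'$, and $\theta$ has rank at most $r'$ at every point of $D$.
\item[iii)] The subcrystals $\sH^+\subset\sH^0$ are constant: $\sH^+=\Lambda^+\otimes\sO$ and $\sH^0=\Lambda\otimes\sO$ for lattices $\Lambda^+\subset\Lambda$ of horizontal sections.
\item[iv)] One has $\deg\omega^\natural\le-r-r'$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:poles}, $s_B|_L$ has a pole at every point of $\Sigma$, for every $L$. So the residue $H_P^+\to H_P^-$ of $s_B$ is injective at each $P\in\Sigma$. It is induced by $c\,\theta_P'$, whence i).

The bundle $\omega/H^+$ is a subbundle of $H^0/H^+\cong\sO^m$ and a quotient of $\omega$. It is therefore the sum of $\sO(-1)^{r'}$ and a trivial bundle, for some $r'$. By \eqref{eq:conj}, $\sO(-p)^{r'}$ is a quotient of $H$, hence of $H^-$. So $r'\le r$. The Higgs field is the second fundamental form of $\omega/H^+$ in $H^0/H^+$, and it kills the trivial summand. This proves ii).

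The bundle $\sH^0/p\sH^0$ is an extension of $\sO^m$ by $B$, so it is trivial. Since $H^1(\PP^1,\sO)=0$, the bundle $\sH^0$ is trivial too, and its only connection is the trivial one. The trivial subbundle $B\subset\sH^0/p\sH^0$ is constant. This proves iii).

Since the residues are injective, $s_B(H^+(-\Sigma))$ is a subbundle of $B$, of degree $-r$. It agrees generically with $\omega^\natural\cap B$, hence everywhere. The image of $\omega^\natural$ in $H^0/H^+$ is a subsheaf of full rank in $\omega/H^+$, so it has degree at most $-r'$. This proves iv).
\end{proof}

\section{Applications}

\subsection{$W_2$-unliftability}
Theorem \ref{thm:nodal} iii) has the following immediate consequence. For Hilbert modular surfaces it extends the range $D\cdot C\le p-1$ of \cite{SXZ} to $D\cdot C\le p$.

\begin{corollary}
Let $M$ be a $W$-scheme with a quasi-finite map to $\sA_g$. Let $Z\subset M_k$ be a nodal curve with a component $D\cong\PP^1$ which meets the rest of $Z$ in at most $p$ points. Then $Z$ has no flat lifting inside $M\otimes W_2$.
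\end{corollary}

\begin{example}\label{ex:drinfeld}
Take an indefinite quaternion algebra over $\Q$ which is ramified at $p$, and a sufficiently small level prime to $p$. By \cite{Dr} and \cite{BC}, a connected component of the corresponding Shimura curve over $W$ is regular and semistable, and its generic fibre is a Mumford curve with limit set $\PP^1(\Q_p)$. It has a finite map to $\sA_2$, and each component of its closed fibre is a line with exactly $p+1$ nodes. So Theorem \ref{thm:nodal} iii) and the dimension bound in Theorem \ref{thm:bowen} are sharp.
\end{example}

\subsection{Removable sets}
We need the purity theorem of Vasiu--Zink \cite[Corollary 4]{VaZ}:
\begin{itemize}
\item[(C)] Let $(R,\mathfrak m)$ be a regular local ring of mixed characteristic and dimension at least $2$, with $p\notin\mathfrak m^p$. Then every abelian scheme over $\Spec R-\{\mathfrak m\}$ extends to $\Spec R$.
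\end{itemize}
As $p\ge3$, this applies at the closed points of a regular semistable curve over $W$.

\begin{lemma}\label{lem:model}
Let $\fU$ be a regular semistable formal curve over $W$. Every map from its generic fibre to $\sA_g^{\rm good}$ comes from a map from $\fU$ to the $p$-adic completion of $\sA_g$.
\end{lemma}

\begin{proof}
We may assume that $\fU$ is affine. By Raynaud's theorem the map is defined on an admissible blow-up of $\fU$, which is an isomorphism outside finitely many closed points. Let $R$ be the completed local ring at such a point, and $Y\to\Spec R$ the induced blow-up. By Grothendieck's existence theorem, the polarized abelian scheme on the $p$-adic completion of $Y$ is algebraizable. This gives a map $Y\to\sA_g$.

By (C), the abelian scheme extends from the punctured spectrum of $R$ to $\Spec R$. So do the polarization and the level structure, as $R$ is normal. Thus $Y\to\sA_g$ factors through $\Spec R$. The exceptional fibres are therefore contracted, and the map descends to $\fU$.
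\end{proof}

The next lemma is well known.

\begin{lemma}\label{lem:bounded}
Let $\sL\subset W$ be compact. Every bounded analytic function $f$ on $\Delta-\sL$ extends to $\Delta$.
\end{lemma}

\begin{proof}
For $\epsilon\in|p|^{\mathbb N}$, let $U_\epsilon$ be the complement in $\Delta$ of the finitely many open discs of radius $\epsilon$ centred in $\sL$. The Mittag-Leffler decomposition on $U_\epsilon$ reads $f=f_\epsilon+\sum f_i$. Here $f_\epsilon$ is analytic on $\Delta$, each $f_i$ is analytic outside one of the discs and vanishes at $\infty$, and all terms have norm at most $\|f\|$. For $\eta\ge\epsilon$ we get $|f-f_\epsilon|\le\|f\|\,\epsilon/\eta$ on $U_\eta$. So $f_\epsilon$ converges to $f$ on every $U_\eta$. By the maximum principle it converges on $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:painleve}]
Start from the formal affine line, blow up the finitely many reductions of points of $\sL$, and repeat. In the limit we obtain a regular semistable formal model $\fU$ of $\Delta-\sL$. Its dual graph is the rooted tree of the discs $a+p^jW$ with $a\in\sL$ and $j\ge0$. The components with $j\ge1$ are projective lines. By Lemma \ref{lem:model} the given map defines an abelian scheme over $\fU$.

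Suppose that the family is not constant on the component attached to $a+p^jW$, with $j\ge1$. By \S\ref{ss:rational} this component has at least $p+1$ active points. So the family is non-constant on at least $p$ of its children. Repeating the argument, we find an infinite subtree in which every vertex has exactly $p$ children. Its ends form a subset of $\sL$ isometric to $p^j\Z_p$, contrary to the hypothesis.

The family is thus constant on all components with $j\ge1$. For each $a\in\sL$, the complement of $\sL$ in the disc $|z-a|\le|p|$ then maps to a single residue polydisc of $\sA_g^{\rm good}$. The coordinate functions extend by Lemma \ref{lem:bounded}. They still have absolute value less than $1$, by the maximum principle. So the map extends.

Finally, Example \ref{ex:drinfeld} gives a map on $\Delta-\Z_p$ which is non-constant on every component of $\fU$. It does not extend, since a map on $\Delta$ is defined on some admissible blow-up, and is therefore constant on all but finitely many of these components.
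\end{proof}

\subsection{The dimension of the limit set}\label{ss:dimension}
Let $X$ and $A$ be as in Theorem \ref{thm:bowen}. Write $g_X$ for the genus of $X$ and $g$ for the relative dimension of $A$. The minimal regular model $\sX$ of $X$ is semistable with rational components. Its dual graph $\sG$ has first Betti number $g_X\ge2$ and no vertex of valency $1$. The universal cover $\sT$ of $\sG$ is the subtree spanned by $\sL$ in the Bruhat--Tits tree of $\mathrm{PGL}_2(K)$; see \cite{GP}.

Let $T$ be the non-backtracking matrix of $\sG$. It is indexed by the oriented edges, and its entry at $(e,e')$ is $1$ if $e'$ follows $e$ and is not its reverse, and $0$ otherwise. It is irreducible, since $\sG$ is connected, has no leaves and is not a cycle. The set $\sL$ is a finite union of cylinder sets in the subshift defined by $T$, and each step in $\sT$ divides diameters by $p$. By the standard formula for such sets, the Hausdorff dimension $\delta$ of $\sL$ is determined by
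$$p^\delta=\text{the spectral radius of }T$$
(compare \cite[\S2]{DM}).

\begin{proposition}\label{prop:dimension}
One has $\delta\ge1$ and $g_X\ge(p+1)/2$. If $\delta=1$, then every vertex of $\sG$ has valency $p+1$ and the family is non-isotrivial on every component of $\sX_k$.
\end{proposition}

\begin{proof}
The birational map from $\sX$ to a proper model over which $A$ extends is defined in codimension one. So $A$ extends to $\sX$ by (C). The degree of the Hodge bundle on $X$ is positive, and it is the sum of its degrees on the components of $\sX_k$. By (A), the family is non-isotrivial on at least one component.

Let $\sG'\subset\sG$ be the full subgraph on the components where the family is non-isotrivial. An active point gives an edge of $\sG'$. So by \S\ref{ss:rational} every vertex of $\sG'$ has valency at least $p+1$ in $\sG'$. Hence the first Betti number of $\sG'$ is at least $(p+1)/2$.

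The non-backtracking matrix $T'$ of $\sG'$ is a principal submatrix of $T$ whose row sums are at least $p$. So $\delta\ge1$. Suppose that $\delta=1$. By the Perron--Frobenius theorem, a proper principal submatrix of $T$ has spectral radius less than $p$, so $\sG'=\sG$. By the same theorem, all row sums of $T$ equal $p$.
\end{proof}

This proves Theorem \ref{thm:bowen} i). Since $\PP^1(\Q_p)$ has dimension $1$, it remains to study the case $\delta=1$, which we assume from now on.

\subsection{The period map}
Let $\fY$ be the topological universal cover of the $p$-adic completion of $\sX$. Its generic fibre is $\Omega=\PP^1-\sL$, and its closed fibre is a tree of lines $D_v$ indexed by the vertices of $\sT$. We now write $\omega$ also for the Hodge bundle over $\sX$ and over $\fY$.

Each $D_v$ has $p+1$ nodes, all of them active, so Proposition \ref{prop:extremal} applies to it. For adjacent vertices $v$ and $u$, parts i) and ii) give $r_v\le r'_u\le r_u$. By symmetry and connectedness, all the integers $r_v$ and $r_v'$ equal one integer $r\ge1$. Hence
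\begin{equation}\label{eq:degrees}
\deg\omega|_{D_v}=(p-1)r,\qquad \deg\omega^\natural_v\le-2r .
\end{equation}
As $2g_X-2$ is $p-1$ times the number of vertices of $\sG$, we get
\begin{equation}\label{eq:global}
\deg\omega|_X=r(2g_X-2).
\end{equation}

Fix a closed fibre $A_0$ of $A$ over $\fY$. By (B), a quasi-isogeny from $A_0$ to a fibre over $D_v$ extends uniquely to a quasi-isogeny from $A_0\times D_v$ to $A_{D_v}$. Since $\sT$ is a tree, the identity of $A_0$ extends to a quasi-isogeny over every finite subtree containing the chosen point. Applying the Dieudonn\'e functor, we obtain a horizontal isomorphism
$$H^1_{dR}(A/\Omega)\cong N\otimes_K\sO_\Omega,\qquad N=H^1_{\rm cris}(A_0/W)[1/p].$$
The group $\Gamma$ acts on $N$ through quasi-isogenies of $A_0$. So it commutes with the Frobenius $F$ of $N$, which is semilinear for the Frobenius $\sigma$ of $K$. The Hodge bundle defines a $\Gamma$-equivariant period map $\Omega\to\mathrm{Gr}(g,N)$.

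The lattices $\Lambda_v^+\subset\Lambda_v$ of Proposition \ref{prop:extremal} iii) now lie in $N$, and $\gamma\Lambda_v=\Lambda_{\gamma v}$ for $\gamma\in\Gamma$.

\begin{lemma}\label{lem:lattices}
Let $u$ and $v$ be vertices of $\sT$.
\begin{itemize}
\item[i)] If they are at distance $t$, then $p^{rt}\bigwedge^j\Lambda_u\subset\bigwedge^j\Lambda_v$ for all $j$.
\item[ii)] If they are at distance $2$, then $p\Lambda_u\subset\Lambda_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e$ be a node joining $D_u$ and $D_v$, and let $M_e\subset N$ be the Dieudonn\'e module of the fibre at $e$. The lattices $\Lambda_v^+$ and $\Lambda_v$ are the inverse images in $M_e$ of the fibres of $H^+$ and $H^0$ at $e$. The same holds for $u$. Since $H^+\subset\omega\subset H^0$ on both components, we have
$$pM_e\subset\Lambda_u^+\subset\Lambda_v\subset M_e,\qquad \mathrm{length}(M_e/\Lambda_v)=r,$$
and likewise with $u$ and $v$ exchanged. This gives i) for $t=1$, and hence for all $t$.

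For ii), let $u'$ be the middle vertex and $e$ the node joining $D_u$ and $D_{u'}$. Then $p\Lambda_u\subset pM_e\subset\Lambda_{u'}^+\subset\Lambda_v$.
\end{proof}

\begin{proposition}\label{prop:period}
The period map extends to a morphism $\PP^1_K\to\mathrm{Gr}(g,N)$ of Pl\"ucker degree at most $2r$.
\end{proposition}

\begin{proof}
Fix a vertex $o$, and write $|v|$ for the distance from $o$ to $v$. A linear form $\ell:\bigwedge^g\Lambda_o\to W$ restricts to a section of $(\det\omega)^{-1}$ over $\Omega$. If this section is non-zero, its divisor on the regular formal scheme $\fY$ has the form
$$Z_\ell-\sum_vw_\ell(v)D_v,$$
with $Z_\ell$ effective and horizontal. At the generic point of $D_v$ the Hodge bundle lies in $\Lambda_v\otimes\sO$. So Lemma \ref{lem:lattices} i) gives
\begin{equation}\label{eq:upper}
w_\ell(v)\le r|v| .
\end{equation}
We intersect the divisor with $D_v$, using $D_v^2=-(p+1)$ and \eqref{eq:degrees}. The result is
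\begin{equation}\label{eq:laplace}
\sum_{u\text{ adjacent to }v}\bigl(w_\ell(u)-w_\ell(v)\bigr)=(p-1)r+Z_\ell\cdot D_v .
\end{equation}

Choose $\ell$ so that its reduction, viewed as a section of $(\det\omega_o^\natural)^{-1}$ on $D_o$, does not vanish at any node. Then $w_\ell(o)=0$, and $Z_\ell\cdot D_o\ge2r$ by \eqref{eq:degrees}. For $v=o$, the right side of \eqref{eq:laplace} is at least $(p+1)r$. By \eqref{eq:upper} the left side is at most $(p+1)r$. Hence $Z_\ell\cdot D_o=2r$, and $w_\ell(u)=r$ whenever $|u|=1$.

Now let $v\ne o$, and assume that \eqref{eq:upper} is an equality at $v$ and at its parent. The parent contributes $-r$ to the left side of \eqref{eq:laplace}, and each of the $p$ children contributes at most $r$. Hence $Z_\ell\cdot D_v=0$, and \eqref{eq:upper} is an equality at the children. By induction $w_\ell(v)=r|v|$ for all $v$. Moreover $Z_\ell$ has degree $2r$ over $W$, and it meets the closed fibre only in smooth points of $D_o$.

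For any other linear form $\ell'$ on $\bigwedge^g\Lambda_o$, the function $\ell'/\ell$ therefore has divisor at least $-Z_\ell$ on $\fY$. In particular it is bounded by $1$ near $\sL$. By Lemma \ref{lem:bounded} it extends to a meromorphic, hence rational, function on $\PP^1_K$, with polar divisor bounded by $Z_\ell$. These functions are the Pl\"ucker coordinates of the period map.
\end{proof}

\subsection{Rigidity}
Write $\bar\omega\subset N\otimes\sO_{\PP^1}$ for the extension of the Hodge bundle given by Proposition \ref{prop:period}. Then $\bar\omega\cong\bigoplus\sO(-a_i)$, with $a_i\ge0$ and $\sum a_i\le2r$. The trivial summands are horizontal. So the generic rank $\rho$ of the Higgs field of $A/X$ satisfies
\begin{equation}\label{eq:rank}
\rho\le\#\{i:a_i>0\}\le2r .
\end{equation}

\begin{proposition}\label{prop:shimura}
One has $\rho=2r$, the family $A$ reaches the Arakelov bound, and $X$ is a Shimura curve.
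\end{proposition}

\begin{proof}
Descend $A/X$ to a finitely generated field and embed this field in $\C$. The Higgs bundle is then polystable of degree $0$ (see \cite{Si}). Both $\ker(\theta|_\omega)$ and $\omega\oplus\bigl(\theta(\omega)\otimes T_X\bigr)$ are Higgs subsheaves, so their degrees are non-positive. With \eqref{eq:global} this gives
$$2r(2g_X-2)=2\deg\omega\le\deg\ker(\theta|_\omega)+\rho\,(2g_X-2)\le\rho\,(2g_X-2).$$
By \eqref{eq:rank} we have $\rho=2r$ and $\deg\ker(\theta|_\omega)=0$. So the kernel splits off as the unitary part. Its complement $\omega'$ in $\omega$ satisfies $2\deg\omega'=(2g_X-2)\rank\omega'$, which is the Arakelov equality. By the theorem of Viehweg--Zuo \cite{ViZ}, in the form stated in \cite[Theorem 1.2]{Mo}, a family of abelian varieties satisfying this equality has a Shimura curve as its base.
\end{proof}

The next statement completes the proof of Theorem \ref{thm:bowen}.

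\begin{proposition}
After a change of coordinate, $\sL=\PP^1(\Q_p)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a tensor decomposition.} As $\rho=2r$, we have $\bar\omega\cong\sO(-1)^{2r}\oplus\sO^{g-2r}$. The same argument applies to the annihilator $\bar\omega^\perp\subset N^\vee\otimes\sO$, which has the same degree and the transposed Higgs field.

Put $N'=H^0(\bar\omega)$, and let $N''\subset N$ be the annihilator of $H^0(\bar\omega^\perp)$. These subspaces are $\Gamma$-stable, and $\dim N''/N'=4r$. Write $\bar\omega/(N'\otimes\sO)=U\otimes\sO(-1)$ with $\dim U=2r$. The fibres of $\bar\omega$ span $N''$, so the induced map $U\otimes K^2\to N''/N'$ is surjective. It is therefore an isomorphism.

The fibre of the Hodge bundle at $z\in\PP^1$ corresponds to $U\otimes z$, where $z$ is viewed as a line in $K^2$. An element $\gamma\in\Gamma$ carries $U\otimes z$ to $U\otimes\gamma z$ for every $z$. So it acts on $U\otimes K^2$ as $\gamma_U\otimes\tilde\gamma$, where $\tilde\gamma\in\mathrm{GL}_2(K)$ lifts $\gamma$.

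\emph{Step 2: eigenvalues.} Let $\gamma\ne1$ have translation length $d$ on $\sT$. Then $\tilde\gamma$ has eigenvalues $a,b$ with $|a/b|=p^d$. Let $z_\gamma$ be the eigenline for $a$. Apply Lemma \ref{lem:lattices} to vertices on the axis of $\gamma$. It shows that on $N$ every eigenvalue of $\gamma^{\pm1}$ has absolute value at most $p^{d/2}$, and that on $\bigwedge^jN$ every eigenvalue of $\gamma^{\pm1}$ has absolute value at most $p^{rd}$.

The eigenvalues of $\gamma$ on $N''/N'$ are $u_ia$ and $u_ib$, where $u_1,\dots,u_{2r}$ are those of $\gamma_U$. The first bound forces $|u_ia|=p^{d/2}$ and $|u_ib|=p^{-d/2}$. The second bound then forces all eigenvalues on $N'$ and on $N/N''$ to be units. Consequently the expanding subspace
$$N_\gamma=\{x\in N:\gamma^{-j}x\to0\text{ as }j\to\infty\}$$
lies in $N''$ and maps isomorphically onto $U\otimes z_\gamma$.

\emph{Step 3: Frobenius.} The map $F$ is a homeomorphism of $N$ commuting with $\Gamma$, so it preserves each $N_\gamma$. It therefore preserves their sum $N_1$, which surjects onto $U\otimes K^2$. The kernel $N_1\cap N'$ consists of the vectors of $N_1$ with bounded orbit under a fixed $\gamma\ne1$, so it is also preserved by $F$. Thus $F$ induces a $\sigma$-semilinear automorphism of $U\otimes K^2$ which preserves every $U\otimes z_\gamma$.

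Choose the coordinate so that $0$, $1$ and $\infty$ are among the points $z_\gamma$. Then this automorphism has the form $F_U\otimes\sigma$, and so $\sigma(z_\gamma)=z_\gamma$ for all $\gamma\neq1$. The points $z_\gamma$ are dense in $\sL$. Hence $\sL\subset\PP^1(\Q_p)$, and $\sT$ is a subtree of the Bruhat--Tits tree of $\mathrm{PGL}_2(\Q_p)$. Both trees are regular of valency $p+1$, so they coincide.
\end{proof}

\begin{thebibliography}{BOSY}

\bibitem[BOSY]{BOSY} B. Bakker, A. Oswal, A. N. Shankar, Z. Yao, \emph{$p$-adic hyperbolicity for Shimura varieties and period images}, arXiv:2509.25461.

\bibitem[BBM]{BBM} P. Berthelot, L. Breen, W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[BC]{BC} J.-F. Boutot, H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque 196--197 (1991), 45--158.

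\bibitem[Bo]{Bo} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979), 11--25.

\bibitem[Ch]{Ch} H. Cheng, \emph{Non-liftability of families of abelian varieties with small $l$-adic local system}, arXiv:2604.17059.

\bibitem[DM]{DM} N.-B. Dang, V. Mehmeti, \emph{Variation of the Hausdorff dimension and degenerations of Schottky groups}, arXiv:2401.06107.

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. 10 (1976), 107--115.

\bibitem[Fa]{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989, 25--80.

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem[GP]{GP} L. Gerritzen, M. van der Put, \emph{Schottky Groups and Mumford Curves}, Lecture Notes in Math. 817, Springer, 1980.

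\bibitem[LSZ]{LSZ} G. Lan, M. Sheng, K. Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019), 3053--3112.

\bibitem[La]{La} A. Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. 19 (2014), 509--540.

\bibitem[M\"o]{Mo} M. M\"oller, \emph{Shimura and Teichm\"uller curves}, J. Mod. Dyn. 5 (2011), 1--32; numbering as in arXiv:math/0501333.

\bibitem[OV]{OV} A. Ogus, V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007), 1--138.

\bibitem[Oo]{Oo} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. 24 (1974), 95--119.

\bibitem[OP]{OP} A. Oswal, G. Pappas, \emph{$p$-adic Borel extension for local Shimura varieties}, arXiv:2502.14109.

\bibitem[OSZ]{OSZ} A. Oswal, A. N. Shankar, X. Zhu, \emph{$p$-adic hyperbolicity for moduli spaces of abelian motives}, with an appendix by A. Patel, arXiv:2310.06104.

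\bibitem[SXZ]{SXZ} M. Sheng, H. Xin, K. Zuo, \emph{A note on the characteristic $p$ nonabelian Hodge theory in the geometric case}, arXiv:1202.3942.

\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[VaZ]{VaZ} A. Vasiu, T. Zink, \emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. 15 (2010), 571--599.

\bibitem[ViZ]{ViZ} E. Viehweg, K. Zuo, \emph{A characterization of certain Shimura curves in the moduli stack of abelian varieties}, J. Differential Geom. 66 (2004), 233--287.

\end{thebibliography}

\end{document}
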